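\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,url}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\newcommand{\E}{\mathbb E}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}

\title[Cancellation in sums over geodesics]{Cancellation in sums over geodesics:\\
the prime geodesic theorem\\ and scattering matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We improve by a power of $X$ the error term in the prime geodesic theorem
for every compact oriented hyperbolic manifold of dimension $n+1>200$. The trace
formula gives the error $\mathcal O(X^{n-1/2+o(1)})$, where $o(1)$ refers to
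$n\to\infty$. We obtain $\mathcal O(X^{n-1+o(1)})$. The same estimate holds
when geodesics are ordered by trace, and then the exponent $n-1$ cannot be
lowered. The proof uses no arithmetic; it is based on Weyl differencing in
the fundamental group and on equidistribution of holonomy. In dimension
two, a related argument gives a subconvex bound on the scattering matrix of
every finite area hyperbolic surface. This answers, in constant curvature,
a question of Dyatlov.
\end{abstract}

\maketitle

\section{Introduction}

The spectral theory of hyperbolic manifolds produces two Dirichlet series
indexed by geodesics. The logarithmic derivative of the Selberg zeta
function is a sum over closed geodesics, and it governs the prime geodesic
theorem. The scattering matrix is a sum over geodesics running from cusp to
cusp. Each series has two obvious estimates: one can count its terms, or one
can use unitarity of the wave group. The standard bounds for general
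manifolds come from balancing these two.

The prime geodesic theorem goes back to Selberg and Huber for surfaces, and
to Gangolli~\cite{gan} and DeGeorge~\cite{deg} in higher dimensions. In
dimension $n+1$, the balancing gives an error of relative size
$X^{-n/(2n+2)}$; see~\cite{sar,gus,a-s}.%
\footnote{A stronger error term $X^{3n/4}$, stated in some papers, was later
corrected to this one; see~\cite{a-s}.}
Power improvements are known for certain arithmetic groups in dimensions two
and three, starting with Iwaniec~\cite{iw1}; see for
example~\cite{s-y,bccfl}. To our knowledge, none was known for general
lattices in any dimension.

For surfaces with cusps, Dyatlov~\cite{dy} deduced from his description of
microlocal limits of Eisenstein functions that the scattering matrix
$S(\lambda)$ tends to zero in strips away from the real line. He asked for
an effective bound, and how it would compare with the convexity bound
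$|\lambda|^{-\Imag\lambda+\varepsilon}$ that the Riemann zeta function gives
on the modular surface. For hyperbolic surfaces the convexity bound follows
from the Phragm\'en--Lindel\"of principle, and in variable negative
curvature a parametrix for $S(\lambda)$ was built by
Bonthonneau~\cite{bon}. What remains is to go beyond convexity.

We obtain cancellation beyond the two obvious estimates in both series. The
principle is this: \textsl{a long geodesic is a product of independently
chosen pieces, and after differencing in some of the pieces its length
becomes a nondegenerate bilinear function of the others}. In high
dimensions, nondegeneracy comes from holonomy. On surfaces it comes from the
nonlinearity of the cross-ratio.

To state the results, let $M=\Gamma\backslash\mathbb H^{n+1}$ be a compact
oriented hyperbolic manifold, with $\Gamma\subset\SO_0(1,n+1)$. A
nontrivial conjugacy class $\gamma$ in $\Gamma$ corresponds to a closed
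geodesic of length $\ell_\gamma$ and holonomy $m_\gamma\in\SO(n)$, and
\begin{equation}\label{e:trace}
\tr\gamma=e^{\ell_\gamma}+e^{-\ell_\gamma}+\tr m_\gamma .
\end{equation}
Let $\Lambda(\gamma)$ be the length of the underlying primitive geodesic.
Write the eigenvalues of the Laplacian in $[0,n^2/4)$ as $s_i(n-s_i)$ with
$n/2<s_i\le n$, and put
$$
\psi(X)=\sum_{e^{\ell_\gamma}\le X}\Lambda(\gamma),\qquad
\psi^*(X)=\sum_{\tr\gamma\le X}\Lambda(\gamma),\qquad
\mathcal M(X)=\sum_i\frac{X^{s_i}}{s_i}.
$$
The classical estimate is
\begin{equation}\label{e:classical}
\psi(X)=\mathcal M(X)+\mathcal O\big(X^{n-\frac n{2n+2}}\big).
\end{equation}

\begin{theo}\label{t:main}
For every compact oriented hyperbolic manifold of dimension $n+1$,
$$
\psi(X)=\mathcal M(X)+\mathcal O(X^{n-\theta}),\qquad
\psi^*(X)=\mathcal M(X)+\mathcal O(X^{n-\theta})
$$
in each of the following cases:
\begin{enumerate}
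\item $n\ge200$ and $\theta=\frac23-\frac{33}n$;
\item $0<\varepsilon<\frac12$, $n\ge e^{C/\varepsilon}$, and
$\theta=1-\varepsilon$. Here $C$ is an absolute constant.
\end{enumerate}
\end{theo}

In both cases $\theta>1/2$, so this improves~\eqref{e:classical} in every
dimension above $200$. We have not optimized the thresholds, and we prove
nothing new about $\psi$ in lower dimensions.

The statement for $\psi^*$ is false with $\theta>1$ in every dimension.
Indeed, let $\Gamma$ consist of integral automorphisms of a quadratic form
over a totally real field, definite at all real places but one. Then
$\tr\gamma$ is an algebraic integer with bounded conjugates, so it takes
$\mathcal O(X)$ values up to $X$. Hence $\psi^*$ has jumps of size at least
$cX^{n-1}$. Thus Theorem~\ref{t:main} is asymptotically sharp for $\psi^*$
as $n\to\infty$. This resembles the lattice point problem for ellipsoids,
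where in high dimensions the general error term matches the jumps present in
the rational case~\cite{b-g}.

Here is an outline of the proof. We need cancellation in a smoothed sum of
$(\tr\gamma)^{it}$ over $\tr\gamma\approx X$. Counting terms gives $X^n$ and
unitarity gives $X^{n/2}t^n$, which is useless for $t\ge X^{1/2}$. We write
$\gamma=\beta_1\cdots\beta_J\alpha\alpha'$. If $\alpha$ and $\alpha'$
interacted only through the $\beta_i$, the sum over them would be a bilinear
form on two spheres, to which the large sieve applies. Because the geodesic
is closed, they also interact directly, and this is the obstacle.

Two pieces of a geodesic at distance $d$ affect its length jointly only at
order $e^{-d}$. Therefore the unwanted part of the phase is, up to a small
error, a sum of terms each of which ignores some $\beta_i$. Differencing in
all the $\beta_i$ removes it. We are left with a bilinear phase whose matrix
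is a signed sum of $2^J$ holonomies. The unitary dual of $\SO_0(1,n+1)$
forces such a sum to have rank proportional to $n$, with very few
exceptions. The large sieve then gains $X^{-cn}$, while the losses have
exponents independent of $n$.

We now turn to surfaces with cusps. Let $S_{jj'}(\lambda)$ be the
coefficient of $y^{1/2+i\lambda}$, in the cusp $j'$, of the Eisenstein
series with incoming term $y^{1/2-i\lambda}$ in the cusp $j$. This agrees
with the normalization of~\cite{dy} up to a factor that is bounded above and
below in strips.

\begin{theo}\label{t:scattering}
For every finite area hyperbolic surface with cusps and every
$0<\nu\le1/2$, there is a constant $C$ such that
$$
|S_{jj'}(t+i\nu)|\le C\big(t^{-6\nu/5}+t^{-1/6-2\nu/3}\big)\log^2t,
\qquad t\ge2 .
$$
\end{theo}

This beats convexity by a power for all $0<\nu<1/2$. On the modular surface
with $\nu=1/4$ it says that $\zeta(1/2+it)=\mathcal O(t^{1/5+\varepsilon})$.
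That is weaker than Weyl's exponent $1/6$, but the proof uses only that the
group is a lattice.

Several of our ideas have precedents. Splitting group elements to create
multilinear sums is central to the work of Bourgain and Dyatlov on Fourier
decay~\cite{b-d}. Equidistribution of holonomy was studied by Sarnak and
Wakayama~\cite{s-w}; we need a version at polynomially small scales, and we
prove it with the power trick of Cowling, Haagerup, and Howe~\cite{chh}.
Subconvexity without arithmetic was established for triple products by
Bernstein and Reznikov~\cite{b-r}. The closest relative of
Proposition~\ref{l:cross} is the nonlinear uncertainty principle of Cohen
and Dyatlov~\cite{c-d}. It also exploits nonlinearity of the phase, for far
more general sets and by means of a projection theorem. For the separated
sets needed here, an elementary argument gives an explicit exponent.

Section~\ref{s:prelim} fixes notation and lists the results that we quote.
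Theorem~\ref{t:main} is proved in Section~\ref{s:proofs}, and
Theorem~\ref{t:scattering} in Section~\ref{s:surfaces}.

\section{Preliminaries}\label{s:prelim}

Constants in $\lesssim$, $\asymp$, and $\mathcal O(\cdot)$ may depend on
$\Gamma$ (hence on $n$), on $\varepsilon$, and on fixed cutoffs, but not on
$X$ or $t$. Singular values of a matrix are denoted by
$\sigma_1\ge\sigma_2\ge\cdots$. We often use Weyl's inequality
$\sigma_{i+i'-1}(B+B')\le\sigma_i(B)+\sigma_{i'}(B')$.

The group $G=\SO_0(1,n+1)$ acts on $\mathbb R^{n+2}$, with basis
$e_0,\dots,e_{n+1}$. Hyperbolic space is the orbit of $o=e_0$, whose
stabilizer is $K=\SO(n+1)$. Let $A=\{a_r\}$ be the group of boosts in the
$(e_0,e_1)$ plane, and let $K_0=\SO(n)$ be its centralizer in $K$.

Each $h\in G$ has a polar decomposition $h=p_x\kappa(h)$, where $p_x$ is the
boost taking $o$ to $x=ho$ and $\kappa=\kappa(h)\in K$. If
$x=(\cosh r,\omega\sinh r)$, then
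\begin{equation}\label{e:polar}
h=\begin{pmatrix}\cosh r&\sinh r\,\omega^T\kappa\\
\sinh r\,\omega&\kappa+(\cosh r-1)\omega\omega^T\kappa\end{pmatrix}.
\end{equation}
For a matrix $h$ with $h_{00}\ne0$, put $\bu(h)=he_0/h_{00}$ and
$\bv(h)=\bu(h^T)$. For $h\in G$, \eqref{e:polar} gives
\begin{equation}\label{e:rank-one}
\|h-h_{00}\bu(h)\bv(h)^T\|\le1,\qquad \rank(h-\kappa(h))\le2 .
\end{equation}

Let $\mathbf e=e_0+e_1$ and
$P=\mathbf e\mathbf e^T/2=\lim_{r\to\infty}e^{-r}a_r$, so that $P^2=P$. We
call $h\in G$ a \textsl{block of size} $R$ if $\|h/R-P\|\le\varepsilon_0$.
We multiply only a bounded number of blocks, and we take $\varepsilon_0$ so
small that all normalized products stay close to $P$. Then all the vectors
$\bu,\bv$ are close to $\mathbf e$. If $h,h'$ are products of blocks,
\eqref{e:rank-one} implies
\begin{equation}\label{e:contract}
\bu(hh')=\bu(h)+\mathcal O(1/h_{00}),\qquad
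\bv(hh')=\bv(h')+\mathcal O(1/h'_{00}).
\end{equation}

We quote three results. For the first, see~\cite{gan,wal}.

\begin{prop}[Trace formula]\label{l:selberg}
Write the eigenvalues of $M$ as $n^2/4+r_i^2$. For even
$g\in C_0^\infty(\mathbb R)$ and $\hat g(r)=\int g(u)e^{iru}\,du$,
$$
\sum_\gamma\frac{\Lambda(\gamma)g(\ell_\gamma)}
{e^{n\ell_\gamma/2}\det(I-e^{-\ell_\gamma}m_\gamma)}
=\sum_i\hat g(r_i)-\int_{\mathbb R}\hat g\,d\mu_M,
$$
where $\mu_M$ is a multiple of the Plancherel measure. For $T\ge1$, both
$\mu_M([-T,T])$ and $\#\{i:|r_i|\le T\}$ are $\mathcal O(T^{n+1})$.
\end{prop}

\begin{prop}[Unitary dual]\label{l:dual}
Let $1\le j\le n/4$. Suppose that an irreducible unitary representation of
$G$ contains a $K$-type whose highest weight $(\tau_1,\tau_2,\dots)$ has
$\tau_{j+1}\ne0$. Then its $K$-finite matrix coefficients are
$\mathcal O(e^{-jd(o,go)})$.
\end{prop}

This follows from the classification in~\cite{hir,k-s}. Tempered
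representations satisfy a stronger bound. Any other unitary representation
is a Langlands quotient attached to a highest weight $\tau'$ of $K_0$ and a
real parameter
$$
0<\nu\le n/2-\#\{i:\tau'_i\ne0\}.
$$
Its $K$-finite coefficients are $\mathcal O(e^{(\nu-n/2)d(o,go)})$. By
Frobenius reciprocity and the branching rule, $\tau'_j\ge\tau_{j+1}>0$, so
$\nu\le n/2-j$.

\begin{prop}[Double large sieve {\cite[Lemma~2.4]{b-i}}]\label{l:dls}
Let $\sigma_1,\dots,\sigma_d\ge0$, and let $\mathcal X,\mathcal Y$ be finite
families of points in a fixed bounded subset of $\mathbb R^d$. Assume that
each family has at most $\mathfrak m$ points in any box with sides
$(1+\sigma_i)^{-1}$. Then for $|a_x|,|b_y|\le1$,
$$
\Big|\sum_{x,y}a_xb_y\exp\Big(i\sum_l\sigma_lx_ly_l\Big)\Big|
\lesssim\mathfrak m\,|\mathcal X|^{1/2}|\mathcal Y|^{1/2}\prod_l(1+\sigma_l)^{1/2}.
$$
\end{prop}

Finally, we recall the box norm~\cite[Appendix~B]{g-t}. Let
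$\beta_1,\dots,\beta_J$ range over finite sets carrying measures of bounded
total mass, and let $\E$ denote integration. Put
$$
\|F\|_\square^{2^J}=\E_{\beta^0,\beta^1}\prod_{\nu\in\{0,1\}^J}
\mathcal C^{|\nu|}F(\beta_1^{\nu_1},\dots,\beta_J^{\nu_J}),
$$
where $\mathcal C$ is complex conjugation. If $|F_i|\le1$ and $F_i$ does not
depend on $\beta_i$, then $J$ applications of the Cauchy--Schwarz inequality
give
\begin{equation}\label{e:box}
|\E\,F\,F_1\cdots F_J|\lesssim\|F\|_\square .
\end{equation}

\section{Proofs}\label{s:proofs}

Let $W\in C_0^\infty(\mathbb R;[0,1])$ equal $1$ near $1$ and be supported
in a sufficiently small neighborhood of $1$. We study
$$
\Sigma(X,t)=\sum_\gamma\Lambda(\gamma)W(\tr\gamma/X)(\tr\gamma)^{it}.
$$
By conjugation symmetry we may take $t>0$.

Fix a relatively compact fundamental domain $\mathcal F$ for $\Gamma$ in
$G$. Suppose that we are given $g_1,\dots,g_m\in\mathcal F$, with
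$g_{m+1}=g_1$, and sizes $R_1,\dots,R_m$. We write $\E_{h_i}$ for $R_i^{-n}$
times the sum over all blocks $h_i\in g_i^{-1}\Gamma g_{i+1}$ of size $R_i$.
Since orbits of $\Gamma$ are uniformly separated, $\E_{h_i}1\lesssim1$. All
estimates below are uniform in the $g_i$.

The first step makes $\Sigma$ multilinear.

\begin{prop}\label{l:factor}
Fix $m$ and $c>0$. Let $R_1\cdots R_m=X$ with all $R_i\ge X^c$. There is a
smooth function $\Theta(B_1,\dots,B_m)$ of $m$ matrices, supported in
$\{\|B_i-P\|<\varepsilon_0\}$ and with uniformly bounded derivatives of each
order, such that
$$
|\Sigma(X,t)|\lesssim X^{n-1}+X^n\sup_{g_1,\dots,g_m}\Big|\E_{h_1,\dots,h_m}
\Theta\Big(\frac{h_1}{R_1},\dots,\frac{h_m}{R_m}\Big)\tr(h_1\cdots h_m)^{it}\Big|.
$$
\end{prop}

\begin{proof}
Let $\chi\ge0$ be a cutoff on matrices, equal to $1$ near $P$ and supported
in a ball much smaller than $\varepsilon_0$. Let
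$B^{(i)}=B_i\cdots B_mB_1\cdots B_{i-1}$ and
$$
\Theta_0=W(\tr B^{(1)})\prod_{i=1}^m\chi\Big(\frac{B^{(i)}}{\tr B^{(1)}}\Big)
\prod_{i=1}^{m-1}\chi(B_i).
$$
Put $h_i=g_i^{-1}\gamma_ig_{i+1}$ and $B_i=h_i/R_i$. Sum
$\Theta_0\tr(h_1\cdots h_m)^{it}$ over all $\gamma_i\in\Gamma$ and integrate
over all $g_i\in\mathcal F$. Unfolding with $\gamma=\gamma_1\cdots\gamma_m$
gives $\sum_\gamma W(\tr\gamma/X)(\tr\gamma)^{it}I_\gamma$, where the sum is
over conjugacy classes and
$$
I_\gamma=\int_{\Gamma_\gamma\backslash G^m}
\prod_{i=1}^m\chi\Big(\frac{g_i^{-1}\gamma g_i}{\tr\gamma}\Big)
\prod_{i=1}^{m-1}\chi\Big(\frac{g_i^{-1}g_{i+1}}{R_i}\Big)\,dg_1\cdots dg_m .
$$
Here the centralizer $\Gamma_\gamma$ acts diagonally.

We may conjugate so that $\gamma=a_{\ell_\gamma}m_\gamma$ and
$\Gamma_\gamma\subset AK_0$. If $g_i^{-1}\gamma g_i/\tr\gamma$ is bounded,
then $g_io$ lies at bounded distance from the axis of $\gamma$. It follows
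that
$$
g_i^{-1}\gamma g_i/\tr\gamma=g_i^{-1}Pg_i+\mathcal O(1/X).
$$
The stabilizer of $P$ under conjugation is $AK_0$. So on the support of the
integrand each $g_i$ is an element of $a_{r_i}K_0$ times an element close to
the identity, and $r_{i+1}-r_i$ is close to $\log R_i$. This region has
measure $\mathcal O(\Lambda(\gamma))$. On it the last factor
$h_m=g_m^{-1}\gamma g_1$ is also a block of size $R_m$, with room to spare,
so we may insert a cutoff in $B_m$ into $\Theta_0$.

Replace $\gamma/\tr\gamma$ by $P$ in $I_\gamma$. The new integrand is
independent of $\gamma$ and invariant under $AK_0$, and
$\Gamma_\gamma\backslash AK_0$ has volume $\Lambda(\gamma)$. Therefore
$$
I_\gamma=\Lambda(\gamma)\big(c_0+\mathcal O(1/X)\big),
$$
where $c_0\asymp1$ does not depend on $\gamma$. Since
$\psi(2X)\lesssim X^n$, the function $\Theta=\Theta_0/c_0$ has the required
properties.
\end{proof}

Next comes the bilinear estimate. For an $(n+2)\times(n+2)$ matrix $L$, let
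$L'$ be its lower right $(n+1)\times(n+1)$ block.

\begin{prop}\label{l:bilinear}
Let $\alpha,\alpha'$ range over blocks of size $N$. Let
$\bu_\alpha=\bu(\alpha)+\mathcal O(1/N)$ and
$\bv_{\alpha'}=\bv(\alpha')+\mathcal O(1/N)$ be vectors with zeroth
coordinate $1$. If $L$ is real and $\sigma_l=\sigma_l(L')$, then
$$
\big|\E_{\alpha,\alpha'}e^{i\bv_{\alpha'}^TL\bu_\alpha}\big|
\lesssim(1+\|L'\|)\prod_{l=1}^{n-1}
\Big((1+\sigma_l)^{-1/2}+\frac{(1+\sigma_l)^{1/2}}N\Big).
$$
\end{prop}

\begin{proof}
Write $\bu_\alpha=(1,x)$ and $\bv_{\alpha'}=(1,y)$. The phase is $y^TL'x$
plus a function of $x$ and a function of $y$. After rotating $x$ and $y$ we
may assume that $L'$ is diagonal.

The points $x$ lie within $\mathcal O(1/N)$ of the sphere $\mathbb S^n$.
Each ball of radius $1/N$ contains $\mathcal O(1)$ of them, because the
points $\alpha o$ are separated. The same holds for the points $y$, using
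$(\alpha')^{-1}o$. The projection of surface measure on $\mathbb S^n$ to
$n-1$ coordinates has bounded density. Hence a box with sides
$(1+\sigma_l)^{-1}$ contains
$$
\mathcal O\Big(N^n\prod_{l=1}^{n-1}\big((1+\sigma_l)^{-1}+N^{-1}\big)\Big)
$$
points of either family. Now apply Proposition~\ref{l:dls}.
\end{proof}

To make our phases linear we use Fourier inversion. For $1\le x\le3$ and
$t\ge X^{2/5}$,
\begin{equation}\label{e:linear}
x^{it}=\int_{t/5}^{3t}b(\xi)e^{i\xi x}\,d\xi+\mathcal O(X^{-\infty}),
\qquad\int|b|\lesssim t^{1/2}.
\end{equation}
Indeed, multiply $x^{it}$ by a cutoff supported in $[1/2,4]$. The Fourier
transform of the product is negligible outside $[t/5,3t]$ by nonstationary
phase, and it is bounded in $L^2$.

The matrices $L$ that arise will have large rank because of the following
bound on holonomy.

\begin{prop}\label{l:holonomy}
Let $\beta$ range over blocks of size $Y$. Let $1\le j\le n/4$ and
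$D=\dim\SO(n+1-2j)$. For all small $\delta>0$ and all $\kappa_0\in K$,
$$
\E_\beta1_{\{\|\kappa(\beta)-\kappa_0\|\le\delta\}}
\lesssim\delta^{-(n+1)}\big(Y^{-j}+\delta^D\big).
$$
\end{prop}

\begin{proof}
Say that $\beta\in g_1^{-1}\Gamma g_2$. Let $\phi\ge0$ be a smooth bump at
scale $\delta$ on $G$, equal to $1$ within distance $C\delta$ of the
identity, with $C$ large. Define $\varphi_1,\varphi_2$ on
$\Gamma\backslash G$ by $\varphi_i(\Gamma g_ih)=\phi(h)$ for $h$ near the
identity, and by zero elsewhere. Then
$\|\varphi_i\|^2\asymp\delta^{\dim G}$.

Let $\mu$ be the law of $p_x$, where $x$ is uniform in the ball of radius
$\log Y+1$ about $o$. Let $\varrho$ be the right regular representation on
$L^2(\Gamma\backslash G)$. Then
$$
I:=\langle\varrho(\mu)\varrho(\kappa_0)\varphi_2,\varphi_1\rangle
=\sum_{\beta\in g_1^{-1}\Gamma g_2}\iint\phi(h)\,\phi(\beta^{-1}hp_x\kappa_0)\,dh\,d\mu(p_x).
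$$

Suppose that $\|\kappa(\beta)-\kappa_0\|\le\delta$, that $h$ is within
$\delta$ of the identity, and that $d(hx,\beta o)\le\delta$. We claim that
$\beta^{-1}hp_x\kappa_0$ is within $\mathcal O(\delta)$ of the identity.
Boosts realize parallel transport, so it suffices to bound the holonomy of
the quadrilateral $o,ho,hx,\beta o$. This quadrilateral is a union of two
triangles, each with a side of length $\mathcal O(\delta)$. The holonomy of
such a triangle is a rotation by its area, which is $\mathcal O(\delta)$.
This proves the claim, and so
\begin{equation}\label{e:I-lower}
I\gtrsim\delta^{\dim G+n+1}\,\E_\beta1_{\{\|\kappa(\beta)-\kappa_0\|\le\delta\}}.
\end{equation}

Let $\Pi$ be the projection onto the $K$-types with $\tau_{j+1}=0$. It
commutes with $\varrho(\kappa_0)$ and with the self-adjoint contraction
$\varrho(\mu)$. We estimate the contributions of $I-\Pi$ and $\Pi$
separately.

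Let $\pi$ be an irreducible constituent of $\varrho$ on which $\Pi$ is not
the identity. Let $\Phi$ be the positive spherical function with eigenvalue
$j(n-j)$, so that $\Phi(g)\asymp e^{-jd(o,go)}$. For a $K$-finite vector
$v$, Proposition~\ref{l:dual} and the mean value property of $\Phi$ give
$$
\langle\pi(\mu)^{2l}v,v\rangle\le C_v\int\Phi\,d\mu^{*2l}
=C_v\Big(\int\Phi\,d\mu\Big)^{2l}.
$$
Letting $l\to\infty$, we get $\|\pi(\mu)\|\le\int\Phi\,d\mu\lesssim Y^{-j}$,
with a constant independent of $\pi$. Therefore
$\|\varrho(\mu)(I-\Pi)\|\lesssim Y^{-j}$.

The function $\varphi_i$ vanishes outside a set of $K$-orbits of measure
$\mathcal O(\delta^{n+1})$. On each orbit it is a smooth bump at scale
$\delta$. Its component of type $\tau$ on that orbit has squared norm
$\mathcal O((\dim\tau)^2\delta^{2\dim K}(1+\delta|\tau|)^{-\infty})$.

If $\tau_{j+1}=0$, then $\tau$ is orthogonal to all roots of $\SO(n+1-2j)$.
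Weyl's dimension formula then gives
$(\dim\tau)^2\lesssim(1+|\tau|)^{\dim K-D-j}$. Such $\tau$ have $j$ free
entries, and summing over them yields
$$
\|\Pi\varphi_i\|^2\lesssim\delta^{n+1+\dim K+D}=\delta^{\dim G+D}.
$$
Altogether $I\lesssim\delta^{\dim G}(Y^{-j}+\delta^D)$. Compare this
with~\eqref{e:I-lower}.
\end{proof}

We can now estimate $\Sigma$. A single differencing suffices for $t$ up to
almost $X^{2/3}$.

\begin{prop}\label{l:key-1}
If $n\ge200$ and $X^{2/5}\le t\le X^{2/3-32/n}$, then
$|\Sigma(X,t)|\lesssim X^{n-2/3}$.
\end{prop}

\begin{proof}
Apply Proposition~\ref{l:factor} with four blocks
$\beta,\alpha,\zeta,\alpha'$ of sizes $Y,N,R,N$, where
$$
Y=X^{21/n},\qquad N=X^{1/3+11/n},\qquad R=X^{1/3-43/n}.
$$
Then $NR\ge t$ and $N^2\ge tX^{54/n}$. Fix $\zeta$, and put
$\bu=\bu(\alpha\zeta)$ and $\bv=\bv(\zeta\alpha')$.

By~\eqref{e:rank-one} and~\eqref{e:contract}, $\alpha\zeta\alpha'$ is a
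positive multiple of a matrix $E=\bu\bv^T+\mathcal O(1/t)$. Hence
$\Theta\cdot(\tr(BE)/\bv^TB\bu)^{it}$ has uniformly bounded derivatives in
$B=\beta/Y$. Expand it in a Fourier integral in $B$. The Fourier transform
is dominated by a fixed integrable function, uniformly in $\alpha,\alpha'$.
It thus suffices to bound
$\E_{\alpha,\alpha'}|\E_\beta c_\beta(\bv^T\beta\bu)^{it}|$ for arbitrary
$|c_\beta|\le1$. By Cauchy--Schwarz, it is enough to show that
\begin{equation}\label{e:pairs}
\E_{\beta_1,\beta_2}\Big|\E_{\alpha,\alpha'}
\Big(\frac{\bv^T\beta_1\bu}{\bv^T\beta_2\bu}\Big)^{it}\Big|\lesssim X^{-4/3}.
\end{equation}
Put $\kappa_i=\kappa(\beta_i)$ and
$$
j=\lceil n/5\rceil,\qquad k=\lceil n/10\rceil+1,\qquad\delta=X^{-23/n^2}.
$$

First consider the pairs with $\sigma_{k+1}(\kappa_1-\kappa_2)\le\delta$.
For these, $\kappa_1^{-1}\kappa_2$ is within $\mathcal O(\delta)$ of a
rotation fixing a subspace of codimension at most $k$. Such a rotation is a
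product of at most $k$ reflections. So for fixed $\beta_1$, the matrix
$\kappa_2$ lies in a union of $\mathcal O(\delta^{-kn})$ balls of radius
$\delta$. For $n\ge200$ we have $kn+n+1\le0.115n^2$ and $D\ge0.176n^2$. By
Proposition~\ref{l:holonomy}, these pairs have total measure
$$
\lesssim X^{2.645}\big(X^{-4.2}+X^{-4.048}\big)\lesssim X^{-4/3}.
$$

For any other pair, apply~\eqref{e:linear} to the numbers
$\bv^T\beta_i\bu/Y$, which are close to $2$. At the cost of a factor $t$,
we reduce to the phase $\bv^TL\bu$ with
$$
L=(\xi_1\beta_1-\xi_2\beta_2)/Y,\qquad\xi_1,\xi_2\in[t/5,3t].
$$
Since $|\xi_1-\xi_2e^{i\vartheta}|^2\ge\xi_1\xi_2|1-e^{i\vartheta}|^2$, we
have $\sigma_{k+1}(\xi_1\kappa_1-\xi_2\kappa_2)\gtrsim t\delta$.
By~\eqref{e:polar}, $YL'$ differs from $\xi_1\kappa_1-\xi_2\kappa_2$ by a
matrix of rank at most $2$. Thus
$$
\sigma_{k-1}(L')\gtrsim t\delta/Y\ge X^{54/n},\qquad
\|L'\|\lesssim t\le N^2X^{-54/n}.
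$$
Proposition~\ref{l:bilinear} applies by~\eqref{e:contract}. All factors in
its product are $\mathcal O(1)$, and the first $k-1$ are
$\mathcal O(X^{-27/n})$. The inner expression in~\eqref{e:pairs} is
therefore $\mathcal O(t^2X^{-2.7})=\mathcal O(X^{-4/3})$.
\end{proof}

For larger $t$ we difference many times. This requires a lower bound on the
rank of a sum of products of holonomies.

\begin{prop}\label{l:rank}
Let $\beta_i^0,\beta_i^1$, $1\le i\le J$, range over blocks of size $Y$, and
put $\kappa_i^l=\kappa(\beta_i^l)$. Fix real numbers $c_\nu$,
$\nu\in\{0,1\}^J$, with $|c_\nu|\asymp1$, and let
$$
Z=\sum_\nu c_\nu\,\kappa_1^{\nu_1}\cdots\kappa_J^{\nu_J}.
$$
Put $k=\lfloor n/4^{J+1}\rfloor$, $j=\lfloor k/12\rfloor$, and
$\delta=Y^{-j/n^2}$, and assume that $j\ge1$. Then
$\sigma_k(Z)\gtrsim\delta^J$ outside a set of $\E$-measure
$\mathcal O(\delta^{kn/2})$.
\end{prop}

\begin{proof}
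Let $k\le l\le n/16$, and let $B,B'$ be $(n+1)\times(n+1)$ matrices with
$\sigma_{4l}(B)\ge\rho>0$. We first show that the set
$$
\mathcal S=\{\kappa\in K:\sigma_l(\kappa B+B')<\delta\rho\}
$$
satisfies
\begin{equation}\label{e:one-step}
\E_\beta1_{\{\kappa(\beta)\in\mathcal S\}}\lesssim\delta^{kn/2}.
\end{equation}

There is a matrix $V$ with $4l$ orthonormal columns such that $V=BV'$ and
$\|V'\|\le1/\rho$. Fix $\kappa_*\in\mathcal S$. If $\kappa$ is within
$\delta$ of $\mathcal S$, then $(\kappa-\kappa_*)V$ is within
$\mathcal O(\delta)$ of a bounded matrix of rank at most $2l$. Those
matrices are covered by $\mathcal O(\delta^{-2l(n+1+4l)})$ balls of radius
$\delta$.

For Haar distributed $\kappa$, the matrix $\kappa V$ is uniform on a Stiefel
manifold of dimension $4l(n+1)-2l(4l+1)$. The difference of the two
exponents is $2l(n-8l)\ge kn$. So the $\delta$-neighborhood of $\mathcal S$
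has Haar measure $\mathcal O(\delta^{kn})$, and $\mathcal S$ is covered by
$\mathcal O(\delta^{kn-\dim K})$ balls of radius $\delta$.

We have $Y^{-j}\le\delta^D$ and $D\ge\dim K-2j(n+1)$. By
Proposition~\ref{l:holonomy}, the left side of~\eqref{e:one-step} is
$\mathcal O(\delta^{kn-(2j+1)(n+1)})$. This proves~\eqref{e:one-step}, since
$j\le k/12$.

Now let $Z_i$ be the sum of $c_\nu\kappa_i^{\nu_i}\cdots\kappa_J^{\nu_J}$
over those $\nu$ with $\nu_1=\dots=\nu_{i-1}=0$. Then $Z_1=Z$,
$Z_{J+1}=c_0I$, and
$$
Z_i=\kappa_i^0Z_{i+1}+Z_i',
$$
where $Z_{i+1}$ and $Z_i'$ do not involve $\beta_i^0$.
Apply~\eqref{e:one-step} in the variable $\beta_i^0$ with $l=4^{i-1}k$, for
$i=J,\dots,1$. Outside a set of measure $\mathcal O(\delta^{kn/2})$ we get
$\sigma_{4^{i-1}k}(Z_i)\ge|c_0|\delta^{J+1-i}$ for every $i$.
\end{proof}

\begin{prop}\label{l:key-2}
There is an absolute constant $C$ with the following property. If
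$0<\varepsilon<1/2$, $n\ge e^{C/\varepsilon}$, and
$X^{2/5}\le t\le X^{1-\varepsilon}$, then $|\Sigma(X,t)|\lesssim X^{n-1}$.
\end{prop}

\begin{proof}
Put
$$
J=\lceil12/\varepsilon\rceil,\qquad Q=(X/t)^{1/3},\qquad N=Q^2,\qquad
Y=(X/N^2)^{1/J}.
$$
Then
\begin{equation}\label{e:sizes}
Q\ge X^{\varepsilon/3},\qquad X^{1/(5J)}\le Y\le X^{1/J},\qquad tY^{-J}=Q.
\end{equation}
Apply Proposition~\ref{l:factor} with blocks $\beta_1,\dots,\beta_J$ of size
$Y$ followed by blocks $\alpha,\alpha'$ of size $N$. Write
$g=\beta_1\cdots\beta_J$, $\bu=\bu(\alpha)$, and $\bv=\bv(\alpha')$.

\smallskip
\textsl{Step 1: removing the direct interaction of $\alpha$ and $\alpha'$.}
Fix $\alpha,\alpha'$. By~\eqref{e:rank-one}, $\alpha\alpha'=cE$ with $c>0$
and $E=\bu\bv^T+\mathcal O(1/N)$. Therefore
$$
\tr(g\alpha\alpha')=c\,(\bv^Tg\bu)\,e^{f(g)},\qquad
f(B)=\log\frac{\tr(BE)}{\bv^TB\bu}.
$$
The function $f$ is homogeneous of degree zero, and all its derivatives near
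$P$ are $\mathcal O(1/N)$.

Put $\bu_a=\bu(\beta_1\cdots\beta_a)$ and $\bv_b=\bv(\beta_b\cdots\beta_J)$,
with $\bu_0=\bv_{J+1}=\mathbf e$. By~\eqref{e:contract},
$$
|\bu_a-\bu_{a-1}|\lesssim Y^{1-a},\qquad|\bv_b-\bv_{b+1}|\lesssim Y^{b-J}.
$$
Let $f_{a,b}=f(\bu_a\bv_b^T)$. This depends only on
$\beta_1,\dots,\beta_a$ and $\beta_b,\dots,\beta_J$.
By~\eqref{e:rank-one}, $f(g)=f_{J,1}+\mathcal O(N^{-1}Y^{-J})$. Telescoping
gives
$$
\begin{gathered}
f_{J,1}=f_{J,J+1}+f_{0,1}-f_{0,J+1}+\sum_{a,b=1}^J\Delta_{ab},\\
\Delta_{ab}=f_{a,b}-f_{a-1,b}-f_{a,b+1}+f_{a-1,b+1}
=\mathcal O(N^{-1}Y^{1-a+b-J}).
\end{gathered}
$$

If $b\ge a+2$, then $\Delta_{ab}$ does not depend on $\beta_{a+1}$.
Otherwise $\Delta_{ab}=\mathcal O(N^{-1}Y^{2-J})$. Within the same error, we
may replace $f_{J,J+1}$ by $f_{J-1,J+1}$, which does not depend on
$\beta_J$, and $f_{0,1}$ by $f_{0,2}$, which does not depend on $\beta_1$.
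Thus
$$
f(g)=\sum_{i=1}^Jf_i+\mathcal E,\qquad
|t\mathcal E|\lesssim tN^{-1}Y^{2-J}=Y^2/Q\le X^{-\varepsilon/6},
$$
where $f_i$ is real and independent of $\beta_i$. Moreover, $\mathcal E$ is
a fixed linear combination of $f(g)$ and the $f_{a,b}$. So it is the
restriction of a smooth function of the matrices $B_i=\beta_i/Y$ with
bounded derivatives.

Replace $e^{it\mathcal E}$ by its Taylor polynomial of degree $J$ in
$t\mathcal E$. The error is $\mathcal O(X^{-1})$. The product of this
polynomial with $\Theta$ has Fourier transform in $(B_1,\dots,B_J)$ of
$L^1$ norm $\mathcal O(X^J)$. Each Fourier character is a product of
functions of single variables $\beta_i$. These factors, and the factors
$e^{itf_i}$, are removed by~\eqref{e:box}. We obtain
$$
\big|\E_{\beta_1,\dots,\beta_J}\Theta\tr(g\alpha\alpha')^{it}\big|
\lesssim X^J\|F_{\alpha,\alpha'}\|_\square+X^{-1},\qquad
F_{\alpha,\alpha'}=(\bv^Tg\bu)^{it}.
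$$
By H\"older's inequality, it remains to prove that
\begin{equation}\label{e:goal}
\E_{\alpha,\alpha'}\|F_{\alpha,\alpha'}\|_\square^{2^J}\lesssim X^{-(J+1)2^J}.
\end{equation}

\smallskip
\textsl{Step 2: the bilinear sum.}
Expand the box norm, and put
$g_\nu=\beta_1^{\nu_1}\cdots\beta_J^{\nu_J}$. Apply~\eqref{e:linear} to each
of the $2^J$ numbers $Y^{-J}\bv^Tg_\nu\bu$. Up to
$\mathcal O(X^{-\infty})$, the left side of~\eqref{e:goal} is
\begin{equation}\label{e:after-linear}
\lesssim X^{2^J}\sup_{|c_\nu|\asymp1}\E_{\beta^0,\beta^1}
\big|\E_{\alpha,\alpha'}e^{i\bv^TL\bu}\big|,\qquad
L=Q\sum_\nu c_\nu g_\nu .
\end{equation}
Here we used $tY^{-J}=Q$. Note that the $c_\nu$ are fixed before we average
over the $\beta$'s.

Let $Z,k,j,\delta$ be as in Proposition~\ref{l:rank}.
By~\eqref{e:rank-one}, $g_\nu$ differs from the product of the corresponding
rotations by a matrix of rank at most $2J$. So $L'-QZ$ has rank at most
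$r=2J\cdot2^J$. Consequently
$$
\|L'\|\lesssim X,\qquad\sigma_l(L')\lesssim Q\quad\text{for }l>r.
$$

By~\eqref{e:sizes}, $\delta^J\ge X^{-1/n}\ge Q^{-1/2}$. Outside the
exceptional set of Proposition~\ref{l:rank} we therefore also have
$\sigma_l(L')\gtrsim Q^{1/2}$ for $l\le k-r$. In the product in
Proposition~\ref{l:bilinear}, the first $r$ factors are $\mathcal O(X)$, the
next $k-2r$ are $\mathcal O(Q^{-1/4})$, and the rest are $\mathcal O(1)$.
Hence the average in~\eqref{e:after-linear} is
$$
\lesssim X^{r+1}Q^{-(k-2r)/4}+\delta^{kn/2}
\le X^{r+1-\varepsilon(k-2r)/12}+X^{-jk/(10Jn)}.
$$
Recall that $k=\lfloor n/4^{J+1}\rfloor$ and $j=\lfloor k/12\rfloor$. If
$n\ge e^{C/\varepsilon}$ with $C$ a large absolute constant, both exponents
are less than $-(J+2)2^J$. This proves~\eqref{e:goal}.
\end{proof}

It remains to add the low frequencies, which the trace formula handles.

\begin{proof}[Proof of Theorem~\ref{t:main}]
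Use Proposition~\ref{l:key-1} in case~(1), and Proposition~\ref{l:key-2}
with $\varepsilon/2$ in case~(2). In either case there is
$\theta'\in(\theta,1)$ such that
\begin{equation}\label{e:summary}
|\Sigma(X,t)|\lesssim X^{n-\theta'}\quad\text{for }X^{2/5}\le|t|\le X^{\theta'}.
\end{equation}
By~\eqref{e:trace}, $|\tr\gamma-e^{\ell_\gamma}|\le n+1$. So it suffices to
treat $\psi^*$.

Put $T_0=X^\theta$ and $T_1=X^{9/20}$. Take
$\phi_0,\phi_1\in C_0^\infty((-1,1))$ with integral $1$, such that
$\phi_0\ge0$ and the moments of $\phi_1$ of orders $1,\dots,20$ vanish.
Define
$$
F_0=1_{(-\infty,\log X]}*T_0\phi_0(T_0\,\cdot),\qquad
F_1=F_0*T_1\phi_1(T_1\,\cdot),
$$
and let $u_\gamma=\log\max(\tr\gamma,1)$.

The function $F_0-F_1$ is supported within $2/T_1$ of $\log X$, where
$W(e^u/X)=1$. Its Fourier transform has modulus
$|\hat\phi_0(t/T_0)|\,|1-\hat\phi_1(t/T_1)|/|t|$. The integral of this
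modulus is $\mathcal O(\log X)$, and the part outside the range
in~\eqref{e:summary} is $\mathcal O(X^{-1})$. Since
$|\Sigma(X,t)|\lesssim X^n$ for all $t$, Fourier inversion gives
$$
\sum_\gamma\Lambda(\gamma)(F_0-F_1)(u_\gamma)=\mathcal O(X^{n-\theta'}\log X).
$$

Next, $F_1'=\mathcal O(T_1)$ is supported within $2/T_1$ of $\log X$.
By~\eqref{e:classical}, the geodesics with
$|\ell_\gamma-\log X|\le3/T_1$ have total weight $\math c X^n/T_1$ at most,
for some constant $c$. For these geodesics
$u_\gamma=\ell_\gamma+\mathcal O(1/X)$. So we may replace $F_1(u_\gamma)$ by
$F_1(\ell_\gamma)$, with total error $\mathcal O(X^{n-1})$.

Apply Proposition~\ref{l:selberg} to
$g(u)=e^{n|u|/2}F_1(|u|)\chi(|u|)$, where $\chi$ vanishes near $0$ and
equals $1$ from the length of the shortest closed geodesic onwards. The left
side is $\sum\Lambda(\gamma)F_1(\ell_\gamma)+\mathcal O(X^{n-1})$. For real
$r$,
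$$
\hat g(r)=\mathcal O\big(X^{n/2}(1+|r|)^{-1}(1+|r|/T_1)^{-\infty}\big).
$$
So the real $r_i$ and the measure $\mu_M$ contribute
$\mathcal O(X^{n/2}T_1^n)=\mathcal O(X^{n-1})$. The eigenvalue $s_i(n-s_i)$
contributes $X^{s_i}/s_i+\mathcal O(X^n/T_0)$. Altogether,
$$
\sum_\gamma\Lambda(\gamma)F_0(u_\gamma)=\mathcal M(X)+\mathcal O(X^{n-\theta}).
$$
Since $\phi_0\ge0$, the left side lies between $\psi^*(Xe^{-1/T_0})$ and
$\psi^*(Xe^{1/T_0})$. Replacing $X$ by $Xe^{\pm2/T_0}$ finishes the proof.
\end{proof}

\section{Hyperbolic surfaces}\label{s:surfaces}

This section is independent of Section~\ref{s:proofs}. On a surface there is
no holonomy. The cancellation comes instead from the fact that
$\partial_x\partial_y\log|x-y|=(x-y)^{-2}$ is not a product of a function of
$x$ and a function of $y$.

We need a nonlinear form of the large sieve. Let $\Psi(p,q)$ range over a
compact family of smooth real phases whose mixed Hessians are nondegenerate
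on a fixed compact subset of $\mathbb R^2\times\mathbb R^2$. Let $\rho\ge1$.
Take families of $\mathfrak n$ points $p$ and $\mathfrak n'$ points $q$
whose product lies in that set, with at most $\mathfrak m$, respectively
$\mathfrak m'$, points in any square of side $1/\rho$. Then
\begin{equation}\label{e:nls}
\Big|\sum_{p,q}e^{i\rho\Psi(p,q)}\Big|
\lesssim\rho\,(\mathfrak n\,\mathfrak m\,\mathfrak n'\,\mathfrak m')^{1/2}.
\end{equation}
Indeed, by H\"ormander's theorem~\cite{hor}, a smooth cutoff of the kernel
$e^{i\rho\Psi}$ defines an operator of norm $\mathcal O(\rho^{-1})$ on
$L^2$. The same holds after applying derivatives $\rho^{-1}\partial$ to the
kernel. By Sobolev's inequality on squares of side $1/\rho$, restriction to
the two families costs factors $\rho\mathfrak m^{1/2}$ and
$\rho(\mathfrak m')^{1/2}$.

\begin{prop}\label{l:cross}
Let $1\le N\le t$ and $t\ge2$. Let $\mathcal X\subset[2,3]$ and
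$\mathcal Y\subset[0,1]$ be $c/N$-separated sets, with $c>0$ fixed. Then for
$|a_x|,|b_y|\le1$,
$$
\Big|\sum_{x,y}a_xb_y(x-y)^{it}\Big|\lesssim N^{13/8}t^{1/8}\log t .
$$
\end{prop}

\begin{proof}
The bound is trivial if $N\le t^{1/3}$, so assume otherwise. Cut both
intervals into cells of length $\ell=\ell_0(N/t)^{1/2}$, where $\ell_0$ is a
small constant. Each cell contains $\mathcal O(N\ell)$ points.

For each pair of cells, bound the operator norm of the corresponding matrix
by its Schatten $4$-norm. By H\"older's inequality over the
$\mathcal O(\ell^{-2})$ pairs of cells, the fourth power of our sum is
$\mathcal O(N^4\ell^{-2}\mathcal S)$, where
$$
\mathcal S=\sum_{x,x'}\sum_{y,y'}
\Big(\frac{(x-y)(x'-y')}{(x-y')(x'-y)}\Big)^{it}.
$$
Here $x,x'$ lie in a common cell, and so do $y,y'$. It suffices to show that
$\mathcal S\lesssim N^3\ell\log^2t$.

The terms with $x=x'$ or $y=y'$ contribute $\mathcal O(N^3\ell)$. Split the
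other terms dyadically, writing $x'=x+au$ and $y'=y+bv$ with
$1/2<|u|,|v|\le1$ and $1/N\lesssim a,b\lesssim\ell$. There are
$\mathcal O(\log^2t)$ pieces. The phase in such a piece is $\rho\Psi$, where
$$
\rho=tab\lesssim N,\qquad
\Psi(x,u;y,v)=uv\int_0^1\!\!\int_0^1\frac{ds\,ds'}{(x+sau-y-s'bv)^2}.
$$
At $a=b=0$ the mixed Hessian of $\Psi$ has determinant $-2uv(x-y)^{-6}$. So
it is uniformly nondegenerate when $\ell_0$ is small.

If $\rho<1$, the piece has
$\mathcal O(N^4ab)=\mathcal O(N^4/t)=\mathcal O(N^3\ell)$ terms. If
$\rho\ge1$, use~\eqref{e:nls} with
$$
\mathfrak n\lesssim N^2a,\qquad
\mathfrak m\lesssim\frac N\rho\Big(1+\frac{Na}\rho\Big),
$$
and with the same bounds, $b$ in place of $a$, for $\mathfrak n'$ and
$\mathfrak m'$. The piece is then
$$
\lesssim N^3\big(a+N/t\big)^{1/2}\big(b+N/t\big)^{1/2}\lesssim N^3\ell.
\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:scattering}]
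Lift the fundamental group to a lattice $\Gamma\subset\SL(2,\mathbb R)$
containing $-I$. Let $\mathcal V_j\subset\mathbb R^2$ be the $\Gamma$-orbit
of the first column of a scaling matrix for the cusp $j$.

We use the following standard facts~\cite[Chapters~2, 3, and~6]{iw2}. Two
vectors $v\ne\pm v'$ in $\mathcal V_j$ satisfy $|\det(v,v')|\ge1$. With
$s=1/2-i\lambda$ and $\Real s>1$,
$$
S_{jj'}(\lambda)=\sqrt\pi\,\frac{\Gamma(s-1/2)}{\Gamma(s)}L(s),\qquad
L(s)=\sum c^{-2s}.
$$
The sum is over $\Gamma$-orbits of pairs
$(v,w)\in\mathcal V_j\times\mathcal V_{j'}$ with $c=\det(v,w)>0$. In
$\Real s\ge1/2$, the function $S_{jj'}$ has only finitely many poles, all in
$(1/2,1]$, and it is bounded in vertical strips away from them. Thus
$L(s)=\mathcal O(|s|^{1/2})$ there.

Fix $s=1/2+\nu-it$. Take nonzero smooth functions $k_1,k_2\ge0$ supported,
respectively, in
$$
\{r(x,1):1\le r\le2,\ 2\le x\le3\}\quad\text{and}\quad
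\{r(y,1):1\le r\le2,\ 0\le y\le1\}.
$$
The group $\SL(2,\mathbb R)$ acts simply transitively on pairs of vectors
with a given nonzero determinant. Therefore
$$
\int_{\SL(2,\mathbb R)}k_1(gv)k_2(gw)\,dg=W_0(\det(v,w))
$$
for some $W_0\in C_0^\infty((0,\infty))$. We normalize so that
$\int W_0(c)\,dc/c=1$. Unfolding gives
$$
\sum c^{-2s}W_0(c/N)=\int_{\SL(2,\mathbb R)/\Gamma}
\sum_{v\in g\mathcal V_j}\sum_{w\in g\mathcal V_{j'}}
\det(v,w)^{-2s}k_1\Big(\frac v{\sqrt N}\Big)k_2\Big(\frac w{\sqrt N}\Big)\,dg .
$$

Write $v=\sqrt N\,r(x,1)$ and $w=\sqrt N\,r'(y,1)$, so that
$\det(v,w)=Nrr'(x-y)$. By the lower bound on determinants, the points $x$
are $1/(4N)$-separated, and so are the points $y$. This holds uniformly in
$g$, even high in the cusps. Separate the variables in the smooth factor
$(x-y)^{-1-2\nu}$ by a Fourier expansion, and apply
Proposition~\ref{l:cross}. Since the quotient has finite volume, we get for
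$1\lesssim N\le t$
\begin{equation}\label{e:dyadic}
\Big|\sum c^{-2s}W_0(c/N)\Big|
\lesssim N^{-1-2\nu}\min\big(N^2,\ N^{13/8}t^{1/8}\log t\big).
\end{equation}

Let $\omega(c)=\int_0^1W_0(c/N)\,dN/N$. This function equals $1$ near zero
and vanishes for large $c$. Its Mellin transform $\widetilde\omega(z)$
decays rapidly on vertical lines and has a single pole, at $z=0$, with
residue $1$. In the formula
$$
\sum c^{-2s}\omega(c/N_0)=\frac1{2\pi i}\int_{\Real z=2}
L(s+z/2)N_0^z\,\widetilde\omega(z)\,dz,\qquad N_0=t^{3/5},
$$
move the contour to $\Real z=-2\nu$. The poles of $L$ occur at
$\Imag z=2t$ and contribute $\mathcal O(t^{-\infty})$. Hence
$$
L(s)=\int_0^{N_0}\sum c^{-2s}W_0(c/N)\,\frac{dN}N
+\mathcal O\big(t^{1/2}N_0^{-2\nu}\big).
$$

The integrand vanishes for small $N$, because the numbers $c$ are bounded
below. Up to a logarithm, the right side of~\eqref{e:dyadic} is largest at
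$N=t^{1/3}$ or at $N=N_0$. Therefore
$$
|L(s)|\lesssim\big(t^{1/3-2\nu/3}+t^{1/2-6\nu/5}\big)\log^2t .
$$
The ratio of gamma functions is $\mathcal O(t^{-1/2})$, and the theorem
follows.
\end{proof}

\end{document}
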